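\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\conj}{\operatorname{conj}}
\newcommand{\inj}{\operatorname{inj}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\FS}{\mathrm{FS}}

\title{Bishop's inequality with the Fubini--Study model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compare geodesic balls in a K\"ahler manifold satisfying $\Ric\geq 2(n+1)g$ with those of $\CP^n$. Bishop's volume inequality, with its equality case, is proved for every radius up to the conjugate radius of the center. Previously the comparison was known only for sufficiently small balls of real analytic metrics. It follows from a new monotonicity: the radius of the Fubini--Study ball of equal volume grows with speed at most one. The proof does not use integrability, so it applies to almost K\"ahler metrics. Radii beyond the first conjugate point are not treated.
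\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Background}
Bishop's theorem \cite{BC64} bounds the volume of a geodesic ball, under a lower bound for the Ricci curvature, by the volume of a ball in a real space form. For K\"ahler manifolds of positive Ricci curvature and complex dimension $n\geq2$ this bound is never attained, and the expected model is the complex projective space.

We normalize the Fubini--Study metric to have holomorphic sectional curvature $4$. Then $\Ric=2(n+1)g$, the diameter is $\pi/2$, and a ball of radius $r$ has volume
$$
V_{\FS}(r)=V_*\sin^{2n}\big(\min\{r,\pi/2\}\big),\qquad V_*:=\frac{\pi^n}{n!}.
$$
The problem is whether
\begin{equation}
\label{eq:problem}
\vol B(p,r)\leq V_{\FS}(r)
\end{equation}
holds on a complete K\"ahler manifold with $\Ric\geq2(n+1)g$.

Under other curvature conditions the answer is known. Li--Wang \cite{LW05} proved volume comparison under a lower bound for the bisectional curvature, and Ni--Zheng \cite{NZ18} under lower bounds for both the holomorphic sectional curvature and the orthogonal Ricci curvature. Very recently \eqref{eq:problem} was obtained from the holomorphic sectional curvature alone \cite{KB26}; see also Datar--Seshadri \cite{DS26} for the total volume.

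G.~Liu \cite{Liu11} asked what survives when only the Ricci curvature is bounded below. He proved the following local result by comparing Taylor coefficients of all orders.

\begin{theorem}[\cite{Liu11}]
\label{thm:Liu}
Let $M$ be a K\"ahler manifold with real analytic metric and $\Ric\geq2(n+1)g$. For each $p\in M$ there is some $r_0=r_0(p,M)>0$ such that $\vol B(p,r)/V_{\FS}(r)$ is non-increasing on $(0,r_0)$.
\end{theorem}

The proof gives no estimate for $r_0$. At the other end of the range, K.~Zhang \cite{Zh22} proved that $\vol(M)\leq V_*$, extending Fujita's theorem \cite{Fuj18} on K\"ahler--Einstein metrics. So \eqref{eq:problem} holds for $r\geq\pi/2$. Xiao--Zhou \cite{XZ26} recently found an analytic proof of this bound, together with a sharp comparison for certain domains built from a Green function. As they point out, the volumes of their domains do not in general bound the volumes of geodesic balls.

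The difficulty with geodesic balls is that the usual proof of Bishop's theorem works one geodesic at a time, and the corresponding statement is false here. Even close to $p$, the polar volume density can exceed that of $\CP^n$ in some directions; see \cite[Section 6]{Liu11} and \cite[Proposition 1.4]{XZ26}.

\subsection{The volume radius}
It costs nothing to work with \emph{almost K\"ahler} manifolds $(M,g,J)$ of real dimension $2n$. Thus $J$ is an orthogonal almost complex structure and $\omega:=g(J\cdot,\cdot)$ is closed. Throughout, $\Ric$ is the Riemannian Ricci tensor and manifolds are connected.

Let $\BB_r\subset T_pM$ be the open ball of radius $r$. The \emph{conjugate radius} $\conj(p)$ is the supremum of those $R$ for which $\exp_p$ is defined and non-singular on $\BB_R$. It is at least the injectivity radius $\inj(p)$. For $0<r\leq\conj(p)$ put
$$
V(r):=\vol\big(\BB_r,\exp_p^*g\big).
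$$
If $M$ is complete, then $\vol B(p,r)\leq V(r)$, with equality for $r\leq\inj(p)$.

\begin{definition}
If $V(r)<V_*$, the \emph{volume radius} is the number $\tau(r)\in(0,\pi/2)$ determined by
$$
V(r)=V_*\sin^{2n}\tau(r).
$$
\end{definition}

\subsection{Main results}
Our first result establishes \eqref{eq:problem} in the whole range in which $\exp_p$ is an immersion. The ball is allowed to meet the cut locus of $p$.

\begin{theorem}
\label{thm:Bishop}
Let $M$ be a complete K\"ahler, or almost K\"ahler, manifold of real dimension $2n$ with $\Ric\geq2(n+1)g$. Then for every $p\in M$ and every $0<r\leq\conj(p)$,
$$
\vol B(p,r)\leq V_{\FS}(r).
$$
If equality holds for one such $r$, then $r\leq\pi/2$ and $B(p,r)$ is holomorphically isometric to a ball of radius $r$ in $\CP^n$. If moreover $r=\pi/2$, then $M$ is $\CP^n$.
\end{theorem}

For example, if the sectional curvature is at most $K$, then Rauch's theorem shows that \eqref{eq:problem} holds for all $r\leq\pi/\sqrt K$. No analyticity and no bound on the derivatives of the curvature is needed.

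Theorem \ref{thm:Bishop} is deduced from the following monotonicity. It requires neither completeness nor any curvature bound in non-radial directions.

\begin{theorem}
\label{thm:monotone}
Let $M$ be an almost K\"ahler manifold, $p\in M$ and $0<R\leq\conj(p)$. Assume that
\begin{equation}
\label{eq:radial}
\Ric(\gamma'(s),\gamma'(s))\geq2(n+1),\qquad 0<s<R,
\end{equation}
for every unit speed geodesic $\gamma$ with $\gamma(0)=p$. Then for all $r\in(0,R)$,
$$
V(r)<V_*\qquad\text{and}\qquad\tau'(r)\leq1.
$$
If $\tau'(r_0)=1$ for one $r_0\in(0,R)$, then $(\BB_{r_0},\exp_p^*g,\exp_p^*J)$ is holomorphically isometric to a ball of radius $r_0$ in $\CP^n$.
\end{theorem}

So the quantity that is monotone here is the difference $r-\tau(r)$, whereas in Theorem \ref{thm:Liu} it is a ratio of volumes. The inequality $\tau'\leq1$ also has isoperimetric and spectral consequences.

\begin{corollary}
\label{cor:iso}
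Let $M$ be as in Theorem \ref{thm:Bishop}, let $0<r<\inj(p)$, and let $B^*\subset\CP^n$ be a geodesic ball with the same volume as $B:=B(p,r)$. Then
$$
\operatorname{area}(\partial B)\leq\operatorname{area}(\partial B^*)\qquad\text{and}\qquad\lambda_1(B)\leq\lambda_1(B^*),
$$
where $\lambda_1$ is the first Dirichlet eigenvalue. Equality in either inequality holds only if $B$ is holomorphically isometric to $B^*$.
\end{corollary}

We stress that these results do not settle \eqref{eq:problem} for all radii. For K\"ahler manifolds, the range not covered by Theorem \ref{thm:Bishop} or by \cite{Zh22} is
$$
\conj(p)<r<\pi/2.
$$
Remark \ref{rem:beyond} explains where our argument stops.

The key ingredient is a pointwise inequality that replaces the false comparison of densities. Let $\Theta$ be the polar volume density, and let $\alpha$ be the primitive of $2\omega$ that vanishes in the radial direction. We show that
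\begin{equation}
\label{eq:key-intro}
\frac{\partial}{\partial r}\bigg(\frac{\sin^{2n}r}{\Theta}\bigg)\geq1+|\alpha|^2,
\end{equation}
with equality on $\CP^n$. Along a single geodesic we have no useful lower bound for $|\alpha|$. On a whole geodesic sphere, however, Stokes' theorem bounds $\alpha$ from below in terms of the enclosed volume. Together these two facts give a closed differential inequality for $V$.

Two classical ideas lie behind this argument. One is Kobayashi's passage from a K\"ahler manifold to a circle bundle over it \cite{Kob63}. Bishop's theorem on such a bundle was used by Gauntlett--Martelli--Sparks--Yau \cite{GMSY07} to bound the total volume. The other is the use of a primitive of the K\"ahler form to relate volume and area, as in Gromov's work on K\"ahler hyperbolicity \cite{Gro91}. The proofs below use only standard Riemannian geometry.

\textbf{Organization.}
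Section \ref{sec:primitive} introduces the radial primitive. In Section \ref{sec:Riccati} we prove \eqref{eq:key-intro}, and in Section \ref{sec:average} we average it and obtain the inequalities in Theorem \ref{thm:monotone}. The equality case is analysed in Section \ref{sec:rigidity}. Theorem \ref{thm:Bishop} and Corollary \ref{cor:iso} are proved in Section \ref{sec:balls}.

\section{The radial primitive}
\label{sec:primitive}

In Sections \ref{sec:primitive}--\ref{sec:rigidity} we work under the assumptions of Theorem \ref{thm:monotone}. We pull back $g$, $J$ and $\omega$ to $\BB_R$ by $\exp_p$ and keep the same names for them.

\subsection{Polar coordinates}
Write $x=r\xi$ with $\xi$ in the unit sphere of $T_pM$. By the Gauss lemma, $\nu:=\partial_r=\nabla r$ is a unit geodesic field on $\BB_R\setminus\{0\}$. A prime denotes the derivative, or the covariant derivative, along $\nu$. The volume form is $\Theta(r,\xi)\,dr\,d\xi$ with $\Theta>0$. Let
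$$
S:=\nabla\nu,\qquad H:=\tr S.
$$
We regard $S$ as a symmetric endomorphism of $\nu^\perp$. The standard formulas are
\begin{equation}
\label{eq:Riccati}
\Theta'=H\Theta,\qquad H'=-|S|^2-\Ric(\nu,\nu),
\end{equation}
and, uniformly in $\xi$ as $r\to0$,
\begin{equation}
\label{eq:asymp}
\Theta=r^{2n-1}\big(1+O(r^2)\big),\qquad H=\frac{2n-1}{r}+O(r).
\end{equation}
By \eqref{eq:radial} and Myers' estimate for conjugate points,
\begin{equation}
\label{eq:Myers}
R\leq\pi\sqrt{\frac{2n-1}{2n+2}}<\pi.
\end{equation}
In particular $\sin r>0$ on $(0,R]$.

For a function $F(r,\xi)$, let $\overline F(r)$ be its average over $\xi$ with respect to the round probability measure. The unit sphere has area $2nV_*$, so
\begin{equation}
\label{eq:def-v}
v(r):=\frac{V(r)}{V_*}=2n\int_0^r\overline\Theta(s)\,ds.
\end{equation}

\subsection{The primitive and its flux}
Using the linear structure of $T_pM$, set
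$$
\alpha_x:=2\int_0^1t\,\omega_{tx}(x,\cdot)\,dt.
$$
Since $\omega$ is closed, this is the primitive given by the Poincar\'e lemma. It is smooth on $\BB_R$ and satisfies
$$
d\alpha=2\omega,\qquad\alpha(\nu)=0,\qquad|\alpha|=O(r).
$$
Let $Y$ be the vector field dual to $\alpha$, and put
$$
b:=\langle Y,J\nu\rangle.
$$
Both $Y$ and $J\nu$ lie in $\nu^\perp$, and $|b|\leq|Y|$.

\begin{lemma}
\label{lem:transport}
One has
$$
Y'+SY=2J\nu,\qquad\text{and hence}\qquad\big(|Y|^2\big)'=4b-2\langle SY,Y\rangle.
$$
\end{lemma}

\begin{proof}
By Cartan's formula and $\alpha(\nu)=0$, we have $\mathcal L_\nu\alpha=\iota_\nu d\alpha=2\langle J\nu,\cdot\rangle$. On the other hand, for any vector $X$,
$$
(\mathcal L_\nu\alpha)(X)=(\nabla_\nu\alpha)(X)+\alpha(\nabla_X\nu)=\langle Y'+SY,X\rangle.
$$
This gives the first identity. Pairing it with $2Y$ gives the second.
\end{proof}

\begin{lemma}
\label{lem:flux}
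For every $r\in(0,R)$ one has $\overline{\Theta b}\,(r)=v(r)$.
\end{lemma}

\begin{proof}
Put $Z:=-JY$, which is smooth on $\BB_R$. Then $\iota_Z\omega=\alpha$, so $\mathcal L_Z\omega=2\omega$. The Riemannian volume form is $\omega^n/n!$, and therefore $\operatorname{div}Z=2n$. Moreover $\langle Z,\nu\rangle=b$. The divergence theorem on $\BB_r$ gives
$$
\int\Theta(r,\xi)\,b(r,\xi)\,d\xi=2nV(r).
$$
Now divide by $2nV_*$.
\end{proof}

\begin{remark}
On $\CP^n$ one has
$$
\Theta=\sin^{2n-1}r\cos r,\qquad Y=\tan r\,J\nu,\qquad S=\cot r\,\Id-\tan r\,J\nu\otimes J\nu.
$$
Here and below, $X\otimes X$ denotes the endomorphism $\langle X,\cdot\rangle X$.
\end{remark}

\section{A Riccati equation with one more dimension}
\label{sec:Riccati}

Geodesic spheres in $\CP^n$ are not umbilic when $n\geq2$, so the estimate $|S|^2\geq H^2/(2n-1)$ loses information on the model. We correct this by enlarging $S$. Along each ray define
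$$
T(r,\xi):=\int_0^r\big(1+|Y|^2\big)(s,\xi)\,ds>0.
$$
On the $2n$-dimensional Euclidean space $\nu^\perp\oplus\RR$, consider the symmetric endomorphism
\begin{equation}
\label{eq:def-hatS}
\widehat S:=
\begin{pmatrix}
S+T^{-1}\,Y\otimes Y & T^{-1}Y-J\nu\\[2pt]
(T^{-1}Y-J\nu)^{\mathsf t} & T^{-1}
\end{pmatrix}.
\end{equation}
On $\CP^n$ one has $T=\tan r$ and $\widehat S=\cot r\,\Id$. The formula is modelled on the shape operator of a distance sphere in the circle bundle with curvature $2\omega$, but we shall check what we need directly.

By \eqref{eq:Riccati}, the trace of $\widehat S$ is
\begin{equation}
\label{eq:hatH}
\widehat H:=\tr\widehat S=H+\frac{1+|Y|^2}{T}=\big(\log(\Theta T)\big)'.
\end{equation}

\begin{lemma}
\label{lem:hatRiccati}
One has $\widehat H'+|\widehat S|^2=2-\Ric(\nu,\nu)$.
\end{lemma}

\begin{proof}
Summing the squared norms of the four blocks in \eqref{eq:def-hatS} gives
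\begin{equation*}
\begin{aligned}
|\widehat S|^2
&=|S|^2+\frac{2\langle SY,Y\rangle}{T}+\frac{|Y|^4}{T^2}
+2\bigg(\frac{|Y|^2}{T^2}-\frac{2b}{T}+1\bigg)+\frac1{T^2}\\
&=|S|^2+\frac{2\langle SY,Y\rangle-4b}{T}+\frac{(1+|Y|^2)^2}{T^2}+2.
\end{aligned}
\end{equation*}
Next, differentiate \eqref{eq:hatH}. By \eqref{eq:Riccati}, Lemma \ref{lem:transport} and $T'=1+|Y|^2$,
$$
\widehat H'=-|S|^2-\Ric(\nu,\nu)+\frac{4b-2\langle SY,Y\rangle}{T}-\frac{(1+|Y|^2)^2}{T^2}.
$$
Adding the two identities proves the lemma.
\end{proof}

\begin{proposition}
\label{prop:m}
The function
$$
m:=\frac{\Theta\,T}{\sin^{2n}r}
$$
satisfies $m'\leq0$ and $0<m\leq1$ along each ray. If $m\equiv1$ on an interval, then $\widehat S=\cot r\,\Id$ on that interval.
\end{proposition}

\begin{proof}
Put $f:=(\Theta T)^{1/2n}$, so that $\widehat H=2nf'/f$. Let $\widehat S^\circ$ be the trace-free part of $\widehat S$. Since $|\widehat S|^2=|\widehat S^\circ|^2+\widehat H^2/2n$, Lemma \ref{lem:hatRiccati} and \eqref{eq:radial} yield
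\begin{equation}
\label{eq:f}
2n\,\frac{f''+f}{f}=\widehat H'+\frac{\widehat H^2}{2n}+2n
=-|\widehat S^\circ|^2-\big(\Ric(\nu,\nu)-2(n+1)\big)\leq0.
\end{equation}
We have $|Y|=O(r)$, hence $T=r+O(r^3)$. Together with \eqref{eq:asymp} and \eqref{eq:hatH}, this gives $f=r+O(r^3)$ and $f'=1+O(r^2)$. Thus the function $f'\sin r-f\cos r$ tends to $0$ at the origin. Its derivative is $(f''+f)\sin r\leq0$, so it is non-positive. Consequently $f/\sin r$ is non-increasing, with limit $1$ at the origin. As $m=(f/\sin r)^{2n}$, the first assertion follows.

If $m\equiv1$ on an interval, then $f=\sin r$ there. So $\widehat H=2n\cot r$, and \eqref{eq:f} forces $\widehat S^\circ=0$.
\end{proof}

We can now eliminate $T$. Put
$$
q:=\frac{\Theta}{\sin^{2n}r}=\frac mT.
$$
The next statement is \eqref{eq:key-intro}.

\begin{corollary}
\label{cor:q}
One has
$$
q'\leq-q^2\big(1+|Y|^2\big).
$$
If equality holds at a point, then $m=1$ at that point.
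\end{corollary}

\begin{proof}
Differentiating $q=m/T$, we find
$$
q'+q^2\big(1+|Y|^2\big)=\frac{m'}{T}-\frac{m(1-m)}{T^2}\big(1+|Y|^2\big).
$$
By Proposition \ref{prop:m}, both terms on the right are non-positive. The second vanishes only where $m=1$.
\end{proof}

\section{Monotonicity of the volume radius}
\label{sec:average}

\subsection{Averaging}
By \eqref{eq:def-v} and Lemma \ref{lem:flux}, both of the following averages are determined by the volume function:
\begin{equation}
\label{eq:u-rho}
u:=\overline q=\frac{v'}{2n\sin^{2n}r},\qquad
\rho:=\overline{qb}=\frac{v}{\sin^{2n}r}.
\end{equation}

\begin{proposition}
\label{prop:ODE}
On $(0,R)$ one has
\begin{equation}
\label{eq:ODE}
u'\leq-u^2-\rho^2.
\end{equation}
If equality holds at $r$, then $m(r,\xi)=1$ for all $\xi$.
\end{proposition}

\begin{proof}
By Corollary \ref{cor:q}, the bound $|Y|\geq|b|$ and the Cauchy--Schwarz inequality,
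$$
u'=\overline{q'}\leq-\overline{q^2\big(1+|Y|^2\big)}\leq-\overline{q^2}-\overline{(qb)^2}\leq-u^2-\rho^2.
$$
All the integrands are continuous in $\xi$. So equality in \eqref{eq:ODE} forces equality in Corollary \ref{cor:q} for every $\xi$.
\end{proof}

\subsection{An energy inequality}
On $\CP^n$ the $2n$-th root of $v$ is $\sin r$. This suggests putting
$$
w:=v^{1/2n},\qquad e:=\sqrt{w^2+(w')^2}.
$$
These functions are smooth on $(0,R)$. Moreover
$$
w'=\frac{\overline\Theta}{w^{2n-1}}>0.
$$
By \eqref{eq:asymp}, as $r\to0$,
\begin{equation}
\label{eq:w-asymp}
w=r+O(r^3),\qquad w'=1+O(r^2),\qquad e\to1.
\end{equation}

\begin{proposition}
\label{prop:energy}
On $(0,R)$ one has
$$
e'\leq\frac{2n\,w'}{\sin r}\,(1-e).
$$
\end{proposition}

\begin{proof}
Write $h:=w/\sin r$. Then \eqref{eq:u-rho} becomes
$$
u=h^{2n}\,\frac{w'}{w},\qquad\rho=h^{2n}.
$$
Since $h'/h=w'/w-\cot r$, we have
$$
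u'=\frac{h^{2n}}{w^2}\Big(ww''+(2n-1)(w')^2-2n\,ww'\cot r\Big),
\qquad
u^2+\rho^2=\frac{h^{4n}}{w^2}\,e^2.
$$
So \eqref{eq:ODE} reads
$$
ww''+(2n-1)(w')^2-2n\,ww'\cot r\leq-h^{2n}e^2,
$$
or equivalently
$$
w(w''+w)\leq\big(1-h^{2n}\big)e^2-2n(w')^2+2n\,ww'\cot r.
$$
By convexity, $1-h^{2n}\leq2n(1-h)$ for every $h>0$. Using also $e^2-(w')^2=w^2$, we obtain
$$
w(w''+w)\leq2n\big(w^2+ww'\cot r-he^2\big)
=\frac{2n\,w}{\sin r}\big(w\sin r+w'\cos r-e^2\big).
$$
The Cauchy--Schwarz inequality gives $w\sin r+w'\cos r\leq e$. Therefore
$$
w''+w\leq\frac{2n}{\sin r}\,e(1-e).
$$
Finally $e'=w'(w''+w)/e$ and $w'>0$, which proves the claim.
\end{proof}

\begin{corollary}
\label{cor:e}
One has $e\leq1$ on $(0,R)$. If $e(r_1)<1$ for some $r_1\in(0,R)$, then there is $c>0$ such that $e\leq1-c$ on $[r_1,R)$.
\end{corollary}

\begin{proof}
Consider the integrating factor
$$
\mu(r):=\exp\int_{R/2}^r\frac{2n\,w'(s)}{\sin s}\,ds.
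$$
Proposition \ref{prop:energy} says that $\mu(1-e)$ is non-decreasing. By \eqref{eq:w-asymp}, both $\mu$ and $1-e$ tend to $0$ at the origin. Hence $\mu(1-e)\geq0$, that is, $e\leq1$.

In particular $w'\leq1$. By \eqref{eq:Myers}, $\mu$ is then bounded above on $[r_1,R)$. On this interval we have
$$
1-e\geq\frac{\mu(r_1)\big(1-e(r_1)\big)}{\mu},
$$
and the second assertion follows.
\end{proof}

\begin{proof}[Proof of the inequalities in Theorem \ref{thm:monotone}]
Since $w^2+(w')^2\leq1$ and $w'>0$, we have $w<1$. So $V=V_*w^{2n}<V_*$, and $\tau=\arcsin w$. Hence
\begin{equation}
\label{eq:tau}
\tau'=\frac{w'}{\sqrt{1-w^2}}\leq1,
\end{equation}
with equality exactly where $e=1$.
\end{proof}

\section{The equality case}
\label{sec:rigidity}

\begin{proposition}
\label{prop:rigid}
Let $0<r_0\leq R$ and assume that $e\equiv1$ on $(0,r_0)$. Then $r_0\leq\pi/2$, and $(\BB_{r_0},g,J)$ is holomorphically isometric to a ball of radius $r_0$ in $\CP^n$.
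\end{proposition}

\begin{proof}
By \eqref{eq:tau} we have $\tau(r)=r$ on $(0,r_0)$. Since $\tau<\pi/2$, this gives $r_0\leq\pi/2$. Also $v=\sin^{2n}r$, so $u=\cot r$ and $\rho=1$, and \eqref{eq:ODE} is an equality. By Propositions \ref{prop:ODE} and \ref{prop:m},
$$
\widehat S=\cot r\,\Id\qquad\text{on }\BB_{r_0}\setminus\{0\}.
$$
Reading off the blocks of \eqref{eq:def-hatS}, we get
\begin{equation}
\label{eq:blocks}
T=\tan r,\qquad Y=\tan r\,J\nu,\qquad S=\cot r\,\Id-\tan r\,J\nu\otimes J\nu.
\end{equation}
Substituting \eqref{eq:blocks} into Lemma \ref{lem:transport} gives
$$
\sec^2r\,J\nu+\tan r\,(J\nu)'+(1-\tan^2r)\,J\nu=2J\nu.
$$
Thus $(J\nu)'=0$. Along the ray with direction $\xi$, the field $J\nu$ is therefore the parallel transport $P_r(J_p\xi)$ of $J_p\xi$. It follows that the line $\RR J\nu$ and its orthogonal complement in $\nu^\perp$ are parallel along the ray. By \eqref{eq:blocks}, $S$ acts on them by $2\cot2r$ and $\cot r$ respectively.

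Let $\eta\perp\xi$, and write $\eta=\eta_1+\eta_2$ with $\eta_1\in\RR J_p\xi$ and $\eta_2\perp J_p\xi$. The Jacobi field $X$ with $X(0)=0$ and $X'(0)=\eta$ satisfies $X'=SX$. Hence
$$
X(r)=\sin r\cos r\,P_r\eta_1+\sin r\,P_r\eta_2.
$$
Let $g_0$ be the round metric on the unit sphere of $T_pM$, and let $\vartheta$ be the $1$-form $\vartheta_\xi(\eta)=\langle J_p\xi,\eta\rangle$ on it. The formula for $X$, together with \eqref{eq:blocks}, shows that in polar coordinates
$$
g=dr^2+\sin^2r\cos^2r\,\vartheta^2+\sin^2r\,(g_0-\vartheta^2),\qquad\alpha=\sin^2r\,\vartheta.
$$
The same formulas hold on $\CP^n$. So a unitary identification of $T_pM$ with a tangent space of $\CP^n$ preserves both $g$ and $\alpha$. It then preserves $\omega=\frac12d\alpha$, and hence $J$.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thm:monotone}]
If $\tau'(r_0)=1$, then $e(r_0)=1$. By Corollary \ref{cor:e} this forces $e\equiv1$ on $(0,r_0)$, and Proposition \ref{prop:rigid} applies.
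\end{proof}

\section{Comparison of geodesic balls}
\label{sec:balls}

\begin{proof}[Proof of Theorem \ref{thm:Bishop}]
We apply the previous sections with $R=r$. Since $M$ is complete, $B(p,r)=\exp_p(\BB_r)$, so $\vol B(p,r)\leq V(r)$. By Theorem \ref{thm:monotone}, the increasing function $\tau$ has a limit $\tau(r^-)\leq\min\{r,\pi/2\}$. Therefore
\begin{equation}
\label{eq:chain}
\vol B(p,r)\leq V(r)=V_*\sin^{2n}\tau(r^-)\leq V_{\FS}(r).
\end{equation}

Now assume that $\vol B(p,r)=V_{\FS}(r)$. Suppose that $e(r_1)<1$ for some $r_1<r$. By Corollary \ref{cor:e}, we have $w\leq e\leq1-c$ on $[r_1,r)$. So $\tau(r^-)<\pi/2$. Also $\tau'<1$ on this interval, so $\tau(r^-)<r$. The last inequality in \eqref{eq:chain} is then strict, a contradiction. Hence $e\equiv1$ on $(0,r)$. By Proposition \ref{prop:rigid}, $r\leq\pi/2$ and the pulled back structure on $\BB_r$ is that of a Fubini--Study ball.

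The map $\exp_p:\BB_r\to B(p,r)$ is a surjective local isometry. If it were not injective, some non-empty open set would be covered at least twice, and the first inequality in \eqref{eq:chain} would be strict. So it is a holomorphic isometry.

Finally let $r=\pi/2$. Then $\Theta=\sin^{2n-1}s\cos s$ for $s<\pi/2$, so every geodesic from $p$ has a conjugate point at distance $\pi/2$. No geodesic minimizes past such a point. Hence $B(p,\pi/2)$ is dense and has full measure in $M$. By continuity, $M$ is K\"ahler with constant holomorphic sectional curvature $4$. Its universal cover is $\CP^n$, and the covering is trivial because $\vol(M)=V_*$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:iso}]
The ball $B^*$ has radius $\tau(r)<\pi/2$. Differentiating $V=V_{\FS}\circ\tau$ gives
$$
\operatorname{area}(\partial B)=\tau'(r)\cdot\operatorname{area}(\partial B^*).
$$
So the assertions about the area follow from Theorem \ref{thm:monotone}.

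The first Dirichlet eigenfunction of $B^*$ is radial. Write it as $\varphi(t)$, where $t$ is the distance to the center. It is positive and superharmonic, so $\varphi'<0$ on $(0,\tau(r))$. Put
$$
\psi:=\varphi\big(\tau(d(p,\cdot))\big).
$$
This is a Lipschitz function on $B$ that vanishes on $\partial B$. The map $\tau(d(p,\cdot))$ pushes the volume measure of $B$ forward to $dV_{\FS}(t)$ on $(0,\tau(r))$. Consequently
$$
\int_B\psi^2=\int_{B^*}\varphi^2,\qquad
\int_B|\nabla\psi|^2=\int_0^r\varphi'(\tau)^2(\tau')^2\,dV\leq\int_{B^*}|\nabla\varphi|^2.
$$
The variational characterization of $\lambda_1$ gives $\lambda_1(B)\leq\lambda_1(B^*)$. Equality forces $\tau'\equiv1$ on $(0,r)$, and Proposition \ref{prop:rigid} applies.
\end{proof}

\begin{remark}
The assumption $d\omega=0$ cannot be dropped. Let $n\geq2$ and consider the round sphere $S^{2n}$ with $\Ric=2(n+1)g$. Stereographic projection makes the complement of a point into a Hermitian manifold. By the equality case of the classical Bishop theorem, its small balls have strictly larger volume than those of $\CP^n$.
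\end{remark}

\begin{remark}
\label{rem:beyond}
Corollary \ref{cor:q} holds along each geodesic up to its own first conjugate point. What requires all geodesics from $p$ to be free of conjugate points is the averaging in Proposition \ref{prop:ODE}, since Lemma \ref{lem:flux} integrates over the whole sphere of directions. If one keeps only minimizing geodesics, then $\alpha$ jumps across the cut locus and Lemma \ref{lem:flux} acquires an extra boundary term. We have not been able to control this term. So we do not know whether \eqref{eq:problem} always holds for $\conj(p)<r<\pi/2$.
\end{remark}

\end{document}
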